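\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\DeclareMathOperator{\Mod}{Mod}
\newcommand{\E}{\mathcal{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Rel}{\mathcal{R}}
\newcommand{\Cuts}{\mathcal{C}}
\newcommand{\conn}{\leftrightarrow}
\newcommand{\nconn}{\nleftrightarrow}

\title{Modulus, cuts, and the percolation threshold of a weighted graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a comparison principle for bond percolation: up to a universal
constant, the threshold for uniform percolation on a weighted graph is a
monotone function of the weights of its cuts, and its reciprocal is concave.
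We deduce that a uniform lower bound on the $p$-modulus of connecting walks,
for any $p>1$, forces percolation, with optimal dependence on $p$. For the
modulus with energy $\rho/\log^a(1/\rho)$, such a lower bound is sufficient
when $a>1$ and necessary when $a=1$. Neither range can be enlarged.
\end{abstract}

\section{Introduction}\label{sec:intro}

Consider first $n+1$ individuals standing in a row, each in contact only with
their immediate neighbors. Suppose that a disease crosses each contact
independently with probability $1-e^{-\tau}$. How large must the exposure time
$\tau$ be for the individual $t$ at one end to infect any prescribed individual
with probability $1/2$? The answer is about $\log n$. If the population forms a
star or a square grid, a bounded $\tau$ is enough. On a general graph, where an
edge of weight $\sigma(e)$ is crossed with probability $1-e^{-\tau\sigma(e)}$,
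call the answer the \emph{threshold} $\tau_*(\sigma)$. Which feature of the
graph determines it?

The min-cut is a natural first guess, but it is too optimistic: it does not
distinguish the row from the star. Effective conductance errs in the other
direction. Between opposite corners of the grid it tends to zero, although the
threshold stays bounded.

These two quantities are the cases $p=1$ and $p=2$ of the $p$-modulus. Albin,
Brunner, Perez, Poggi-Corradini and Wiens~\cite{ABPPW} proposed modulus as a
measure of how easily a disease travels, and asked whether other values of $p$
have applications. In percolation theory, the search for geometric conditions
that force a phase transition on a general graph goes back to Benjamini and
Schramm~\cite{BS}. This paper shows that the threshold is governed by a modulus
lying logarithmically close to $p=1$. Below, $C$ and $c$ denote positive
universal constants, and $M_p$ is the least $p$-modulus of the walks joining a
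vertex to $t$.

\begin{itemize}
\item We prove a comparison principle (Theorem~\ref{thm:compare}). If every cut
is at least as heavy for $\sigma$ as for $\sigma_1+\dots+\sigma_k$, then
\[
\frac1{\tau_*(\sigma)}\ge c\sum_{i=1}^k\frac1{\tau_*(\sigma_i)}.
\]
The graphs share a vertex set but need not share any edges, and $c$ does not
depend on $k$. In particular, cut sparsifiers preserve the threshold up to a
constant factor.

\item By duality, $1/\tau_*$ is comparable to the $1$-modulus of a family of
networks (Theorem~\ref{thm:dual}). This turns the task of proving percolation
into a deterministic problem in metric spaces.

\item Using this formulation, we show that
\[
\tau_*\le\frac{C}{(p-1)M_p}\qquad(1<p\le2),
\]
and the order in $p-1$ is optimal. For a logarithmic modulus, defined in
Section~\ref{sec:prelim}, we obtain the two-sided estimate
\[
\frac{c}{M_{[1]}}\le\tau_*\le\frac{C}{(a-1)^2M_{[a]}}\qquad(1<a\le2).
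\]
On $n$ vertices, $M_{[1]}$ determines the threshold to within a factor
$C(\log\log n)^2$, where the min-cut leaves a factor $\log n$
(Theorem~\ref{thm:main}).

\item On infinite graphs, this gives a sufficient condition for a phase
transition which is close to being necessary for uniform percolation
(Section~\ref{sec:infinite}). It contains both the uniform transience criterion
of~\cite{EST} and the recent theorem that isoperimetric dimension greater than
one suffices (see~\cite{HST}), and it applies to graphs satisfying neither
hypothesis.
\end{itemize}

Earlier work, and the ideas borrowed from it, are described in
Section~\ref{sec:related}.

\section{The threshold and the modulus}\label{sec:prelim}

\subsection{Graphs, cuts, and percolation}

Until Section~\ref{sec:infinite}, $V$ is a finite set with at least two
elements and a distinguished \emph{root} $t$. Let $E$ be the set of all
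unordered pairs of distinct vertices. A \emph{weight} is a function
$\sigma:E\to[0,\infty)$, and its graph consists of the pairs of positive
weight. Parallel edges are always merged by adding their weights. The weight
called $\sigma$ is assumed to have a connected graph; auxiliary weights need
not.

Write $\sigma(F)=\sum_{e\in F}\sigma(e)$. For
$\varnothing\ne S\subseteq V\setminus\{t\}$, the \emph{cut} $\partial S$ is the
set of pairs with exactly one endpoint in $S$. For $\phi:V\to\mathbb R$ and
$e=\{x,y\}$, put $|\nabla\phi|(e)=|\phi(x)-\phi(y)|$.

Under $\PP_w$, each $e\in E$ is \emph{open} independently with probability
$1-e^{-w(e)}$. A configuration is identified with its set of open edges, its
components are called \emph{clusters}, and $A\conn B$ means that some cluster
meets both $A$ and $B$. The threshold is
\[
\tau_*(w):=\inf\{\tau>0:\ \PP_{\tau w}(v\conn t)\ge1/2\ \text{ for all }v\in V\},
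\]
with $\inf\varnothing=\infty$. We use three standard facts.
\begin{itemize}
\item The union of independent samples of $\PP_w$ and $\PP_{w'}$ has law
$\PP_{w+w'}$.
\item \emph{Thinning.} For $0<\eta\le1$, a sample of $\PP_{\eta w}$ is obtained
from a sample of $\PP_w$ by retaining each open edge independently with
probability $(1-e^{-\eta w(e)})/(1-e^{-w(e)})\ge\eta$.
\item \emph{Harris' inequality}~\cite{Harris}. Increasing events $A$ and $B$
satisfy $\PP_w(A\cap B)\ge\PP_w(A)\PP_w(B)$.
\end{itemize}

A weight $\nu$ is \emph{reliable} if $\PP_\nu(v\conn t)\ge3/4$ for every $v$.
By the first fact, $2\tau_*(w)w$ is reliable whenever $\tau_*(w)<\infty$. If
$\nu$ is reliable, every cut has $\nu$-weight at least $\log4>1$.

\subsection{Energy and modulus}

A \emph{gauge} is a nondecreasing function $h:(0,\infty)\to(0,1]$ such that
$h(1)=1$ and $h(x)/x$ is nonincreasing. Put $\Phi(x)=xh(x)$ and $\Phi(0)=0$.
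Then
\begin{equation}\label{eq:doubling}
h(qx)\le qh(x)\quad\text{and}\quad\Phi(qx)\le q^2\Phi(x)\qquad(q\ge1).
\end{equation}
Let $\Gamma(v,t)$ be the family of walks from $v$ to $t$ in the graph of
$\sigma$. A density $\rho:E\to[0,\infty)$ is \emph{admissible} if its sum along
each of these walks is at least $1$. Define
\[
\E_h(\rho):=\sum_{e\in E}\sigma(e)\Phi(\rho(e)),\qquad
\Mod_h(\Gamma(v,t)):=\inf_{\rho\text{ admissible}}\E_h(\rho),\qquad
M_h:=\min_{v\ne t}\Mod_h(\Gamma(v,t)).
\]
If $|\phi(v)-\phi(t)|=1$, then $|\nabla\phi|$ is admissible. Conversely, given
an admissible $\rho$, let $\phi$ be the $\rho$-distance from $v$, truncated at
$1$. Then $|\nabla\phi|\le\rho$ on the graph of $\sigma$. Hence
\begin{equation}\label{eq:potential}
\Mod_h(\Gamma(v,t))=\inf\{\E_h(|\nabla\phi|):\ \phi:V\to[0,1],\ \phi(v)=0,\ \phi(t)=1\}.
\end{equation}

Two families of gauges will be used, each extended by $1$ for $x>1$. For
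$1\le p\le2$, the gauge $x^{p-1}$ gives the usual $p$-modulus, and we write
$\Mod_p$ and $M_p$. Recall from~\cite{ABPPW} that $\Mod_1(\Gamma(v,t))$ is the
least weight of a cut separating $v$ from $t$. For $1\le a\le2$, the
\emph{logarithmic gauge} is
\[
h_a(x):=\Bigl(1+\tfrac12\log\tfrac1x\Bigr)^{-a},
\]
and we write $\Mod_{[a]}$ and $M_{[a]}$.

\subsection{An instructive example}\label{sec:row}

Return to the row of $n$ edges of weight $1$, rooted at one end. Its threshold
solves $(1-e^{-\tau})^n=1/2$, so $\tau_*=\log n+O(1)$. The density
$\rho\equiv1/n$ is extremal for the walks from the far end, and
\[
M_p=n^{1-p},\qquad M_{[a]}=\bigl(1+\tfrac12\log n\bigr)^{-a}.
\]
Thus $\tau_*M_1$ is unbounded. Taking $n=\lceil e^{1/(p-1)}\rceil$ gives
$\tau_*M_p\ge c/(p-1)$. Finally, $\tau_*M_{[1]}$ stays between two positive
constants, whereas $\tau_*M_{[a]}\to0$ for each $a>1$.

\section{Dependence on the weights}\label{sec:compare}

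The comparison principle is proved by a Peierls argument. We sum over the
possible lightest closed cuts for one weight, and use percolation with a second
weight to bound the sum.

\subsection{Connecting a set of vertices}

\begin{lemma}\label{lem:glue}
For each $\alpha\in(0,1)$ there is a constant $C_\alpha$ with the following
property. Let $w$ be a weight and $Z$ a nonempty set of vertices such that
$\PP_w(Z_1\conn Z\setminus Z_1)\ge\alpha$ whenever
$\varnothing\ne Z_1\subsetneq Z$. Then
\[
\PP_{2w}(Z\text{ lies in one cluster})\ge e^{-C_\alpha(|Z|-1)}.
\]
\end{lemma}

\begin{proof}
Let $\zeta_0$ have law $\PP_w$, and obtain $\zeta_{j+1}$ from $\zeta_j$ by
adding an independent sample of $\PP_{\eta_jw}$, where $\eta_j=2^{-j-1}$. The
union of the $\zeta_j$ has law $\PP_{2w}$. Call a cluster of $\zeta_j$
\emph{marked} if it meets $Z$, and let $k_j+1$ be the number of marked
clusters.

Condition on the union $D$ of the marked clusters of $\zeta_j$, and on the
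states in $\zeta_0,\dots,\zeta_j$ of all edges with an endpoint in $D$. This
determines $k_0,\dots,k_j$ and does not change the law of the other edges.
Suppose $k_j\ge1$, and let $\zeta'$ be a fresh sample of $\PP_w$ on the edges
with an endpoint in $D$. The conditional law of $\zeta_j\cup\zeta'$ dominates
$\PP_w$. So each marked cluster is joined in $\zeta_j\cup\zeta'$ to some other
marked cluster with probability at least $\alpha$. With probability at least
$\alpha/2$, this happens for at least a fraction $\alpha/2$ of the marked
clusters.

For each such cluster choose a shortest joining path. Its interior vertices lie
outside $D$, so it uses at most two edges of $\zeta'$. Altogether at most
$2(k_j+1)\le4k_j$ edges of $\zeta'$ are used. On the edges with an endpoint in
$D$, generate the increment from $\zeta_j$ to $\zeta_{j+1}$ by thinning
$\zeta'$. All the chosen edges are retained with probability at least
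$\eta_j^{4k_j}$, and then the number of marked clusters falls by at least
$\alpha k_j/4$. Thus
\[
\PP\bigl(k_{j+1}\le(1-\alpha/4)k_j\ \big|\ k_0,\dots,k_j\bigr)
\ge(\alpha\eta_j^4/2)^{k_j},
\]
which also holds when $k_j=0$. The probability that all these decreases occur
is at least
\[
\exp\Bigl(-(|Z|-1)\sum_{j\ge0}(1-\alpha/4)^j\log\frac{2}{\alpha\eta_j^4}\Bigr).
\]
The series converges, and on this event $k_j=0$ for large $j$.
\end{proof}

\subsection{The lightest closed cut}

In the next two lemmas, $s\ne t$ is fixed and every cut is assumed to have
$\sigma$-weight at least $1$. Let $\Cuts$ be the set of cuts $\partial S$ with
$s\in S\subseteq V\setminus\{t\}$. For $\Pi\in\Cuts$, let $\PP_w^\Pi$ denote
percolation in which the edges of $\Pi$ are kept closed. A cut $\partial U$,
with $\varnothing\ne U\subseteq V\setminus\{s,t\}$, is \emph{$\Pi$-thin} if
$\sigma(\partial U\setminus\Pi)\le1/4$. Define
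\[
q(\Pi):=\PP_\sigma^\Pi(\text{every $\Pi$-thin cut contains an open edge}).
\]

\begin{lemma}\label{lem:thin}
For $\tau\ge1$,
\[
\PP_{\tau\sigma}(s\nconn t)\le\sum_{\Pi\in\Cuts}q(\Pi)\,e^{-(\tau-4\log\tau)\sigma(\Pi)}.
\]
\end{lemma}

\begin{proof}
If $s\nconn t$, choose a closed cut $\Pi=\partial S\in\Cuts$ of least weight.
If $\partial U$ is $\Pi$-thin, then $\sigma(\partial U\cap\Pi)\ge3/4$, so the
cut $\partial(S\triangle U)=\Pi\triangle\partial U\in\Cuts$ is lighter than
$\Pi$. It therefore contains an open edge, which lies in
$\partial U\setminus\Pi$. Hence
\begin{equation}\label{eq:union}
\PP_{\tau\sigma}(s\nconn t)\le\sum_{\Pi\in\Cuts}e^{-\tau\sigma(\Pi)}\,
\PP^\Pi_{\tau\sigma}(\text{every $\Pi$-thin cut contains an open edge}).
\end{equation}

Fix $\Pi$, and let $\{e_1,\dots,e_r\}$ be an inclusion-minimal set meeting all
$\Pi$-thin cuts. There are $\Pi$-thin cuts $\partial U_1,\dots,\partial U_r$
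with $e_j\in\partial U_i$ exactly when $i=j$. The indicators of the $U_i$ are
then linearly independent, so their Venn diagram has at least $r$ nonempty
cells inside $\bigcup_iU_i$. The boundary of each cell has weight at least $1$
and lies in $\bigcup_i\partial U_i$. An edge belongs to at most two of these
boundaries. Therefore
\[
r\le2\sigma\Bigl(\bigcup_i\partial U_i\Bigr)\le2\sigma(\Pi)+\frac r2,
\]
and $r\le4\sigma(\Pi)$. By thinning with $\eta=1/\tau$, the probability on the
right of~\eqref{eq:union} is at most $\tau^{4\sigma(\Pi)}q(\Pi)$.
\end{proof}

The next lemma holds for every reliable weight, whether or not it is related to
$\sigma$.

\begin{lemma}\label{lem:sum}
There is a universal constant $C_0$ such that, for every reliable $\nu$,
\[
\sum_{\Pi\in\Cuts}q(\Pi)\,e^{-C_0(\sigma(\Pi)+\nu(\Pi))}\le1.
\]
\end{lemma}

\begin{proof}
Put $w=\sigma+\nu$ and let $\xi$ have law $\PP_{3w}$. Let $H$ be the set of
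configurations in which every vertex is connected to $\{s,t\}$. If $\xi\in H$
and $\partial S\in\Cuts$ is closed, then $S$ is the cluster of $s$. So the
events $\{\xi\in H,\ \xi\cap\Pi=\varnothing\}$, $\Pi\in\Cuts$, are disjoint.
Since $\PP(\xi\in H)>0$, it suffices to fix $\Pi$ and prove
\begin{equation}\label{eq:goal}
\PP(\xi\in H,\ \xi\cap\Pi=\varnothing)\ge q(\Pi)\,e^{-C_0w(\Pi)}\,\PP(\xi\in H).
\end{equation}

\emph{Step 1: few edges of $\Pi$ are needed.} Let $e=\{u,v\}$. If
$\xi\cup\{e\}\in H$ and $\xi$ connects both $u$ and $v$ to $t$, then
$\xi\in H$. The second condition has probability at least $1/2$, so Harris'
inequality gives $\PP(\xi\cup\{e\}\in H)\le2\PP(\xi\in H)$. It follows that
$\PP(e\in\xi\mid\xi\in H)\le6w(e)$. By Markov's inequality,
$|\xi\cap\Pi|\le12w(\Pi)$ with conditional probability at least $1/2$. As
$\xi\cap\Pi$ and $\xi\setminus\Pi$ are independent, there is a deterministic
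set $A\subseteq\Pi$ with
\begin{equation}\label{eq:A}
|A|\le12w(\Pi),\qquad
\PP\bigl((\xi\setminus\Pi)\cup A\in H\bigr)\ge\tfrac12\PP(\xi\in H).
\end{equation}

\emph{Step 2: a small set which every vertex can reach.} Let $Z^0$ consist of
$s$, $t$ and the endpoints of $A$. As long as some vertex $u_i$ has
$\PP_\nu^\Pi(u_i\conn Z^{i-1})<1/2$, put $Z^i=Z^{i-1}\cup\{u_i\}$. This stops
after $N$ steps at a set $Z$ with
\begin{equation}\label{eq:net}
\PP_\nu^\Pi(u\conn Z)\ge1/2\qquad\text{for all }u\in V.
\end{equation}
Let $\omega$ have law $\PP_\nu$. For each $i$, with probability at least $1/4$,
the vertex $u_i$ is connected to $t$ in $\omega$ but is not connected to
$Z^{i-1}$ in $\omega\setminus\Pi$. In that case its cluster in
$\omega\setminus\Pi$ contains an endpoint of an edge of $\omega\cap\Pi$. The
clusters arising in this way from different $i$ are distinct. Taking
expectations gives $N/4\le2\nu(\Pi)$, and so $|Z\setminus\{s,t\}|\le32w(\Pi)$.

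\emph{Step 3: connecting that set.} Let $F\subseteq E\setminus\Pi$ be any set
meeting all $\Pi$-thin cuts, and regard its edges as open. We claim that, for
every partition $Z=Z_1\cup Z_2$ with $Z_1\ne\varnothing$ and $s,t\in Z_2$,
\begin{equation}\label{eq:cross}
\PP_w^\Pi(Z_1\conn Z_2)\ge1/80.
\end{equation}
Let $U=\{u:\PP_\nu^\Pi(u\conn Z_1)\ge1/4\}$, still with $F$ open. This set
contains $Z_1$. If it meets $Z_2$, the claim holds. Otherwise it avoids $s$ and
$t$. No edge of $F$ lies in $\partial U$, since its endpoints have equal
connection probabilities. Hence $\partial U$ is not $\Pi$-thin, and a sample of
$\PP_\sigma^\Pi$ contains an edge $\{u,v\}$ with $u\in U$ and $v\notin U$ with
probability at least $1-e^{-1/4}$. By~\eqref{eq:net},
$\PP_\nu^\Pi(v\conn Z_2)\ge1/4$. By Harris' inequality, an independent sample
of $\PP_\nu^\Pi$ connects $u$ to $Z_1$ and $v$ to $Z_2$ with probability at
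least $1/16$. This proves~\eqref{eq:cross}.

Now $\xi\setminus\Pi$ dominates the union of a sample $F$ of $\PP_\sigma^\Pi$
and an independent sample of $\PP_{2w}^\Pi$. With probability $q(\Pi)$, the set
$F$ meets all $\Pi$-thin cuts. Given such an $F$, apply Lemma~\ref{lem:glue}
after deleting $\Pi$, contracting $F$, and identifying $s$ with $t$. We obtain
\begin{equation}\label{eq:Z}
\PP\bigl(\xi\setminus\Pi\text{ connects every vertex of $Z$ to }\{s,t\}\bigr)
\ge q(\Pi)\,e^{-Cw(\Pi)}.
\end{equation}

The events in~\eqref{eq:A} and~\eqref{eq:Z} are increasing, and together they
imply $\xi\setminus\Pi\in H$. Independently of them, $\Pi$ is closed with
probability $e^{-3w(\Pi)}$. Harris' inequality and $w(\Pi)\ge1$ now
give~\eqref{eq:goal}.
\end{proof}

\subsection{The comparison principle}

\begin{theorem}\label{thm:compare}
Let $\sigma,\sigma_1,\dots,\sigma_k$ be weights on $V$ such that
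$\sum_i\sigma_i(\partial S)\le\sigma(\partial S)$ for every cut. Then
\[
\frac1{\tau_*(\sigma)}\ge c\sum_{i=1}^k\frac1{\tau_*(\sigma_i)}.
\]
\end{theorem}

\begin{proof}
Discard the indices with $\tau_*(\sigma_i)=\infty$; we may assume that some
remain. Scale all weights by a common factor so that
$\sum_i1/\tau_*(\sigma_i)=2$. The numbers $\alpha_i=1/(2\tau_*(\sigma_i))$ sum
to $1$, the weights $\nu_i=\sigma_i/\alpha_i$ are reliable, and
$\sum_i\alpha_i\nu_i(\Pi)\le\sigma(\Pi)$ for every cut $\Pi$. In particular,
every cut has $\sigma$-weight at least $1$.

Fix $s\ne t$. The numbers $q(\Pi)$ do not depend on $i$. Averaging
Lemma~\ref{lem:sum} over $i$ and using convexity of the exponential gives
\[
\sum_{\Pi\in\Cuts}q(\Pi)\,e^{-2C_0\sigma(\Pi)}\le1.
\]
Choose a universal $\tau\ge2$ with $\tau-4\log\tau-2C_0\ge\tau/2$. By
Lemma~\ref{lem:thin},
\[
\PP_{\tau\sigma}(s\nconn t)\le\max_{\Pi\in\Cuts}e^{-\tau\sigma(\Pi)/2}<1/2.
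\]
Thus $\tau_*(\sigma)\le\tau$.
\end{proof}

\begin{remark}
If two weights agree on all cuts to within a factor $K$, their thresholds agree
to within a factor $CK$. This applies whenever their Dirichlet forms agree to
within a factor $K$. In particular, the sparsifiers of Bencz\'ur and
Karger~\cite{BK} and of Batson, Spielman and Srivastava~\cite{BSS} preserve the
threshold up to a universal factor.
\end{remark}

\section{Dual formulation}\label{sec:dual}

Let $\Rel$ be the family of all reliable weights on $V$. It does not depend on
$\sigma$. In analogy with the length of a family of walks, define for a
pseudometric $d$ on $V$
\[
\ell_d(\nu):=\sum_{e\in E}\nu(e)d(e),\qquad
\ell_d(\Rel):=\inf_{\nu\in\Rel}\ell_d(\nu).
\]
Thus $\ell_d(\Rel)$ is the cost of the cheapest reliable network in the space
$(V,d)$.

\begin{theorem}\label{thm:dual}
Let $K=\sup_d\ell_d(\Rel)/\ell_d(\sigma)$, where $d$ ranges over the metrics on
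$V$. Then
\[
K/2\le\tau_*(\sigma)\le CK.
\]
\end{theorem}

\begin{proof}
The first inequality holds because $2\tau_*(\sigma)\sigma\in\Rel$. Also $K>0$,
since reliable weights give every cut weight at least $1$.

We claim that some convex combination $\sum_i\alpha_i\nu_i$ of reliable weights
is at most $2K\sigma$ on every cut. Consider the set of vectors, indexed by
cuts, which dominate the cut weights of some such combination. It is convex and
upward closed. If it omits $(2K\sigma(\partial S))_S$, separation gives numbers
$y_S\ge0$, not all zero, such that the pseudometric
$d_0=\sum_Sy_S\mathbf 1_{\partial S}$ satisfies
\[
\ell_{d_0}(\Rel)\ge2K\ell_{d_0}(\sigma)>0.
\]
Adding a small constant to all distances between distinct points produces a
metric contradicting the definition of $K$. This proves the claim. Now apply
Theorem~\ref{thm:compare} to the weights $\sigma_i=\alpha_i\nu_i/(2K)$, for
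which $1/\tau_*(\sigma_i)\ge\alpha_i/(2K)$.
\end{proof}

\begin{remark}
Equivalently, $1/\tau_*(\sigma)$ is comparable to
$\inf\{\sum_e\sigma(e)d(e):\ell_d(\Rel)\ge1\}$. This is the $1$-modulus of the
family of objects $\Rel$, in the sense of~\cite{AP}, with the densities
restricted to metrics.
\end{remark}

\section{Connections between modulus and the threshold}\label{sec:modulus}

\subsection{Small modulus prevents transmission}

The bound in this direction holds for each pair of vertices separately.

\begin{theorem}\label{thm:necessary}
For every $s\ne t$ and $\tau>0$,
\[
\PP_{\tau\sigma}(s\conn t)\le C\tau\Mod_{[1]}(\Gamma(s,t)).
\]
\end{theorem}

\begin{proof}
Take $\phi:V\to[0,1]$ with $\phi(s)=0$ and $\phi(t)=1$, and put
$\eta=\tau\E_{h_1}(|\nabla\phi|)$. By~\eqref{eq:potential} it suffices to bound
the probability by $C\eta$, and we may assume $\eta\le1/2$. Let $I_e$ be the
open interval between the values of $\phi$ at the endpoints of $e$. The
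function
\[
\beta(x)=\tau\sum_{e:\,x\in I_e}\sigma(e)h_1(|I_e|)
\]
has integral $\eta$, so $B=\{x\in[0,1]:\beta(x)\le2\eta\}$ has measure at least
$1/2$. Put $w(x,y)=\tau\sigma(\{e:x,y\in I_e\})$. For $x\in B$ and $y\ne x$,
\[
w(x,y)\le\frac{\beta(x)}{h_1(|x-y|)}\le2\eta+\eta\log\frac1{|x-y|}.
\]
Call $x$ \emph{uncovered} if $x\notin I_e$ for every open edge $e$, and let
\[
X=\frac1{|B|}\int_Be^{w(x,x)}\mathbf 1\{x\text{ is uncovered}\}\,dx.
\]
Then $X$ has mean $1$, and
\[
\operatorname{Var}X=\frac1{|B|^2}\iint_{B^2}\bigl(e^{w(x,y)}-1\bigr)\,dx\,dy
\le4\Bigl(\frac{2e^{2\eta}}{(1-\eta)(2-\eta)}-1\Bigr)\le C\eta.
\]
An open path from $s$ to $t$ covers all but finitely many points of $[0,1]$,
and so forces $X=0$. Chebyshev's inequality finishes the proof.
\end{proof}

\subsection{Large modulus forces transmission}

Fix a gauge $h$ and a power of two $b\ge4$. Write $M=M_h$ and
\[
\Lambda_b(h):=\log b\,\sum_{i\ge1}\log(i+1)\,h(b^{1-i}).
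\]
In view of Theorem~\ref{thm:dual}, we take an arbitrary metric $d$ and build a
reliable network whose cost is comparable to that of $\sigma$. Each vertex will
reach the root by a route passing through increasing distance scales. Where the
graph is well connected, the route crosses many scales in one stage, along
edges of large weight.

Rescale $d$ so that distinct vertices are more than $4$ apart, and choose a
power of two $L$ such that the diameter is at most $b^L$. A \emph{block} is an
interval $J=[j,j+m)\subseteq[0,L)$ whose \emph{length} $m$ belongs to
$\{1,2,4,\dots\}$ and divides $j$. Any two blocks are nested or disjoint. The
\emph{radii} of $J$ are $r_J=b^j$ and $R_J=b^{j+m}$. Define
\[
\sigma_J(e):=\sigma(e)\,h\Bigl(b^{1-m}\min\Bigl\{1,\frac{d(e)}{r_J}\Bigr\}\Bigr)
\max\Bigl\{1,\frac{d(e)}{R_J}\Bigr\}^{1/2}.
\]
A \emph{cutoff} for a vertex $v$ and a block $J$ is a $(4/r_J)$-Lipschitz
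function $\phi:V\to[0,1]$ such that
\[
\phi(t)=0,\qquad \phi(x)=1\text{ if }d(x,v)\le r_J/4,\qquad
\phi(x)=0\text{ if }d(x,v)\ge5R_J.
\]
Call $v$ \emph{weak} for $J$ if some cutoff has
$\sum_e\sigma_J(e)|\nabla\phi|(e)<M/512$, and \emph{strong} otherwise. The root
has no cutoffs, so it is always strong.

\begin{lemma}\label{lem:weak}
Each vertex is weak for fewer than $b^{m-1}$ blocks of length $m$. In
particular, every vertex is strong for every block of length $1$.
\end{lemma}

\begin{proof}
Suppose $v$ is weak for $N=b^{m-1}$ blocks $J_1,\dots,J_N$ of length $m$,
listed in increasing order, with radii $r_i,R_i$ and witnessing cutoffs
$\phi_i$. Their average $\phi$ has $\phi(v)=1$ and $\phi(t)=0$.

Fix an edge $e$ and put $x_i=|\nabla\phi_i|(e)/N$. Suppose some $x_i$ is
nonzero, and let $i^*$ be the largest such index. The numbers
$q_i=4\cdot2^{(i^*-i)/2}$, $i\le i^*$, satisfy $\sum_i1/q_i\le1$. Hence
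$\sum_ix_i\le\max_iq_ix_i$, and~\eqref{eq:doubling} gives
\[
\Phi(|\nabla\phi|(e))\le16\sum_{i\le i^*}2^{i^*-i}\Phi(x_i).
\]
Let $x_i\ne0$ and $k=i^*-i$. Some endpoint of $e$ is within $5R_i$ of $v$, and
some endpoint is farther than $r_{i^*}/4$ from $v$. If $k\ge4$, then
$r_{i^*}\ge4^{k-1}R_i$, so $d(e)\ge(4^{k-2}-5)R_i\ge4^{k-3}R_i$. Thus, for
every $k$,
\[
2^k\le8\max\{1,d(e)/R_i\}^{1/2}.
\]
The Lipschitz bound and~\eqref{eq:doubling} also give
$h(x_i)\le4h(b^{1-m}\min\{1,d(e)/r_i\})$. Combining these estimates and summing
over $e$,
\[
M\le\E_h(|\nabla\phi|)\le\frac{512}{N}\sum_{i=1}^N\sum_e\sigma_{J_i}(e)|\nabla\phi_i|(e)<M,
\]
a contradiction.
\end{proof}

For each block $J$, let $X_J$ be a maximal set of strong vertices which
contains $t$ and has pairwise distances at least $r_J$. Every vertex that is
strong for $J$ lies within $r_J$ of $X_J$.

\begin{lemma}\label{lem:forest}
Let $J$ be a block of length $m$. There are a forest $T_J$ on $X_J$ and a set
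$Y_J\subseteq X_J\setminus\{t\}$ with the following properties. Every point of
$X_J$ is joined to $Y_J\cup\{t\}$ by a path in $T_J$ of $d$-length at most
$R_J$, and hence of at most $b^m$ edges. Moreover,
\[
\sum_{e\in T_J}d(e)+R_J|Y_J|\le\frac CM\sum_{e\in E}\sigma_J(e)\min\{d(e),R_J\}.
\]
\end{lemma}

\begin{proof}
We drop the subscripts on $X,T,Y,r,R$. For $u>0$, join two points of $X$ when
their distance is less than $u$. Call the resulting components
\emph{$u$-components}, and let $n(u)$ count those not containing $t$. Let $T$
be a minimum spanning forest of this graph for $u=R$, and let $d(T)$ be its
total length. By Kruskal's algorithm, every $u$-component with $u\le R$ is
spanned by a subtree of $T$, and
\[
Q:=\int_0^Rn(u)\,du=d(T)+R\,n(R).
\]
Choose $Y\cup\{t\}$ maximal among the sets containing $t$ whose points are more
than $R$ apart in the path metric of $T$. This gives the required paths. In a
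tree containing at least two chosen points, the balls of radius $R/2$ about
them, with edges viewed as intervals, are disjoint and each has length at least
$R/2$. Hence $|Y|\le n(R)+2d(T)/R$, and it suffices to bound $Q$.

From now on, $u$ ranges over $r,2r,4r,\dots,R/2$. Since $n$ is nonincreasing
and is constant on $(0,r]$, we have $Q\le2\sum_uu\,n(u)$. For each $u$, at most
$Q/(4R)$ of the $u$-components have diameter at least $4R$. Let $\mathcal K_u$
be the set of $u$-components which avoid $t$ and have diameter less than $4R$.
Since $\sum_uu<R$,
\begin{equation}\label{eq:Q}
Q\le4\sum_uu\,|\mathcal K_u|.
\end{equation}

For $K\in\mathcal K_u$, let $\phi_{u,K}(x)$ be $2-4d(x,K)/u$, truncated to
$[0,1]$. This is a cutoff for $J$ and any point of $K$. Those points are
strong, so
\begin{equation}\label{eq:strong}
\sum_e\sigma_J(e)|\nabla\phi_{u,K}|(e)\ge M/512.
\end{equation}
We claim that every edge $e=\{x,y\}$ satisfies
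\begin{equation}\label{eq:moats}
\sum_u\sum_{K\in\mathcal K_u}u\,|\nabla\phi_{u,K}|(e)\le C\min\{d(e),R\}.
\end{equation}
For fixed $u$ the cutoffs have disjoint supports, so at most two terms of the
inner sum are nonzero. The scales $u\le8d(e)$ therefore contribute at most
$2\min\{16d(e),R\}$.

Suppose $u>8d(e)$ and $|\nabla\phi_{u,K}|(e)\ne0$. Then $u/8<d(x,K)<5u/8$. All
other $u$-components are at distance at least $u$ from $K$, so
$u/8<d(x,X)<5u/8$. This holds for at most three values of $u$, and each
contributes at most $8d(e)$ by the Lipschitz bound. Such scales exist only if
$d(e)<R$. This proves~\eqref{eq:moats}, and the lemma follows
from~\eqref{eq:Q}--\eqref{eq:moats}.
\end{proof}

\begin{theorem}\label{thm:sufficient}
For every gauge $h$ and every power of two $b\ge4$,
\[
\tau_*(\sigma)\le\frac{C\Lambda_b(h)}{M_h}.
\]
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:dual}, it suffices to find a reliable $\nu$ with
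$\ell_d(\nu)\le C\Lambda_b(h)\ell_d(\sigma)/M$.

\emph{The network.} For a vertex $y$ and an integer $0\le j<L$, let $J(y,j)$ be
the longest block starting at $j$ for which some vertex within $3b^j$ of $y$ is
strong. It exists by Lemma~\ref{lem:weak}. Choose a point
$f(y,j)\in X_{J(y,j)}$ within $4b^j$ of $y$, and put $f(y,L)=t$. Note that
$f(y,0)=y$, by the normalization of $d$.

For each block $J=[j,j+m)$, add weight $6m\log b$ to every edge of $T_J$, and
to every \emph{link} $\{y,f(y,j+m)\}$ with $y\in Y_J$. Links whose endpoints
coincide are omitted. Let $\nu$ be the resulting weight.

\emph{Reliability.} Fix $v\ne t$, and define a route starting with $y_0=v$ and
$j_0=0$. Given $y_i$ and $j_i$, move to $f(y_i,j_i)$. If $j_i=L$, the route has
reached $t$. Otherwise write $J_i=J(y_i,j_i)=[j_i,j_{i+1})$ and follow the path
of Lemma~\ref{lem:forest} to a point $y_{i+1}\in Y_{J_i}\cup\{t\}$. Stop if
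this point is $t$, and otherwise repeat. The route ends at $t$ and uses only
edges of $\nu$. By induction,
\begin{equation}\label{eq:near}
d(v,y_i)\le3b^{j_i},
\end{equation}
because $3b^{j_i}+4b^{j_i}+b^{j_{i+1}}\le3b^{j_{i+1}}$.

Let $J_i$ have length $m<L$, and let $\widehat J$ be the block of length $2m$
containing it. The blocks of the route partition an initial segment of $[0,L)$,
and none of them contains $\widehat J$. So one of them, say $J_{i'}$, has the
same starting point as $\widehat J$ and is shorter. By the maximality of
$J(y_{i'},j_{i'})$ and by~\eqref{eq:near}, the vertex $v$ is weak for
$\widehat J$. Lemma~\ref{lem:weak} shows that the route uses at most
$2b^{2m-1}\le b^{2m}$ blocks of length $m$. This bound is trivial for $m=L$.

Each such block contributes at most $b^m+1\le b^{2m}$ edges, including its
outgoing link. Each of these edges is closed with probability at most
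$b^{-6m}$. Hence
\[
\PP_\nu(v\nconn t)\le\sum_{m\ge1}b^{-2m}<1/4.
\]

\emph{Cost.} Links leaving $Y_J$ have length at most $4R_J$. By
Lemma~\ref{lem:forest},
\begin{equation}\label{eq:cost}
\ell_d(\nu)\le\frac{C\log b}{M}\sum_{e\in E}\ \sum_{m=1,2,4,\dots}m
\sum_{|J|=m}\sigma_J(e)\min\{d(e),R_J\}.
\end{equation}
Fix $e$ and $m$, and put $g(i)=h(b^{1-i})$. A block with $R_J\le d(e)$
contributes $\sigma(e)g(m)\sqrt{d(e)R_J}$ to the innermost sum. These terms add
up to at most $2\sigma(e)d(e)g(m)$. Number the remaining blocks $k=0,1,2,\dots$
in increasing order. The first contributes at most $\sigma(e)d(e)g(m)$. For
$k\ge1$ we have $r_J\ge b^{(k-1)m}d(e)$, so the contribution is at most
$\sigma(e)d(e)g(km)$. Thus the innermost sum is at most
$4\sigma(e)d(e)\sum_{k\ge1}g(km)$. Since $g$ is nonincreasing,
\[
\sum_{m=1,2,4,\dots}m\sum_{k\ge1}g(km)
\le2\sum_{m=1,2,4,\dots}\ \sum_{i\ge m/2}g(i)
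\le C\sum_{i\ge1}\log(i+1)\,g(i).
\]
Substituting in~\eqref{eq:cost} completes the proof.
\end{proof}

\subsection{Dependence on the parameters $p$ and $a$}

\begin{theorem}\label{thm:main}
On every finite connected rooted weighted graph, for $1<p\le2$ and $1<a\le2$,
\begin{equation}\label{eq:main}
\frac{c}{M_{[1]}}\le\tau_*\le
C\min\Bigl\{\frac1{(p-1)M_p},\ \frac1{(a-1)^2M_{[a]}}\Bigr\}.
\end{equation}
If the graph has $n\ge3$ vertices, then also
$\tau_*\le C(\log\log n)^2/M_{[1]}$.
\end{theorem}

\begin{proof}
The lower bound follows from Theorem~\ref{thm:necessary}. For the upper bounds
we apply Theorem~\ref{thm:sufficient}. If $h(x)=x^{p-1}$, take
$b=4^{\lceil1/(p-1)\rceil}$. Then $h(b^{1-i})\le4^{1-i}$ and
$\Lambda_b(h)\le C/(p-1)$. For the logarithmic gauge,
\[
\Lambda_4(h_a)\le C\sum_{i\ge1}i^{-a}\log(i+1)\le C(a-1)^{-2}.
\]

For the last assertion, use the gauge $h(x)=\min\{h_1(x),\,nx\,h_1(1/n)\}$. We
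have $h(4^{1-i})\le\min\{C/i,\,n4^{1-i}\}$, so
$\Lambda_4(h)\le C(\log\log n)^2$. If $\rho$ is admissible, then so is
$\rho'=2\rho\mathbf 1\{\rho\ge1/(2n)\}$, because every walk contains a path
with the same endpoints and fewer than $n$ edges. On $[1/(2n),\infty)$ we have
$h\ge h_1/2$. By~\eqref{eq:doubling}, $\E_{h_1}(\rho')\le8\E_h(\rho)$, and
hence $M_h\ge M_{[1]}/8$.
\end{proof}

\begin{remark}
The example of Section~\ref{sec:row} shows that the factor $1/(p-1)$ has the
optimal order, and that $M_{[1]}$ cannot be replaced in the lower bound by
$M_{[a]}$ for any $a>1$. Exponents $p>2$ are covered by the inequality
$M_p\le M_2$ of~\cite{ABPPW}.
\end{remark}

\section{Infinite graphs}\label{sec:infinite}

\subsection{Uniform percolation}

Let $G$ be an infinite, connected, locally finite weighted graph. Exhaust its
vertex set by increasing finite sets $V_n$, and form $G_n$ by identifying all
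vertices outside $V_n$ to a root $t$. The probability of $v\conn t$ in $G_n$
decreases to the probability $\PP_{\tau\sigma}(v\conn\infty)$ that $v$ lies in
an infinite cluster. Define $\Mod_h(\Gamma(v,\infty))$ as the corresponding
decreasing limit of moduli, and put
\[
M_h:=\inf_v\Mod_h(\Gamma(v,\infty)),\qquad
\tau_*:=\inf\bigl\{\tau:\ \inf_v\PP_{\tau\sigma}(v\conn\infty)\ge1/2\bigr\}.
\]
We say that $G$ \emph{percolates uniformly} if $\tau_*<\infty$. By
superposition, this is equivalent to $\inf_v\PP_{\tau\sigma}(v\conn\infty)>0$
for some $\tau$. For an unweighted graph, it implies that the critical
probability of bond percolation is at most $1-e^{-\tau_*}<1$.

\begin{corollary}\label{cor:infinite}
Theorem~\ref{thm:compare}, with its hypothesis imposed on finite sets $S$, and
the inequalities~\eqref{eq:main} hold for infinite graphs. In particular, for
every $a\in(1,2]$,
\[
M_{[a]}>0\quad\Longrightarrow\quad G\text{ percolates uniformly}
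\quad\Longrightarrow\quad M_{[1]}>0,
\]
and $G$ percolates uniformly if $M_p>0$ for some $p>1$.
\end{corollary}

\begin{proof}
We have $\tau_*(G)=\sup_n\tau_*(G_n)$ and $M_h(G)=\inf_nM_h(G_n)$, and the cuts
of $G_n$ are boundaries of finite sets in $G$.
\end{proof}

\subsection{Relation to isoperimetry}

\begin{lemma}\label{lem:iso}
Suppose $\sigma(\partial S)\ge\psi(|S|)$ for all finite nonempty $S$, where
$\psi$ is positive and nondecreasing. Then, for every gauge,
\[
M_h\ge\tfrac12\inf_{k\ge1}\psi(k)\,h\bigl(1/(4k^2)\bigr).
\]
\end{lemma}

\begin{proof}
Let $\phi$ be a potential on $G_n$ as in~\eqref{eq:potential}, with values
$0=z_0<\dots<z_N=1$. Put $\delta_k=z_k-z_{k-1}$ and $S_k=\{\phi<z_k\}$. Then
$|S_k|\ge k$, and $|\nabla\phi|\ge\delta_k$ on $\partial S_k$. Therefore
\[
\E_h(|\nabla\phi|)=\sum_k\delta_k\sum_{e\in\partial S_k}\sigma(e)h(|\nabla\phi|(e))
\ge\sum_k\delta_k\,\psi(k)h(\delta_k).
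\]
The gaps with $\delta_k<1/(4k^2)$ add up to less than $1/2$, and the remaining
gaps give the bound.
\end{proof}

Thus Corollary~\ref{cor:infinite} applies when $\psi(k)$ is a positive multiple
of $k^\varepsilon$ with $\varepsilon>0$, or of $\log^a(ek)$ with $a>1$.

It also applies in the absence of any isoperimetric growth. Replace each edge
of $\mathbb Z^2$ by a grid $\{1,\dots,r\}^3$, attached by one edge at each of
two opposite corners, with $r\to\infty$ along an enumeration of the edges. This
graph is recurrent, as one sees by contracting the cubes. Each of its infinite
connected subgraphs contains arbitrarily large finite sets with at most two
boundary edges. On the other hand, effective resistances within the cubes are
uniformly bounded, and $\Mod_p\ge\Mod_2$ for $p\le2$. So the $p$-energy of a
potential on a cube and its two attaching edges is at least $c$ times the $p$th
power of its oscillation there. Since $\mathbb Z^2$ has $M_p>0$ for $1<p<2$, so
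does the modified graph.

\subsection{Failure at the endpoint}

\begin{theorem}
There is an infinite, connected, locally finite graph with $M_{[1]}>0$ on
which, for every $\tau$, all clusters are almost surely finite.
\end{theorem}

\begin{proof}
We describe it as a multigraph with unit weights. Let $B_0$ be a single edge.
Obtain $B_i$ by placing two copies of $B_{i-1}$ in parallel, and then placing
$2^{2^i}$ copies of the result in series. The two terminals of $B_i$ are joined
by $2^i$ edge-disjoint paths, and $B_i$ has $N_i\le2^{3\cdot2^i}$ edges. Let
$G$ consist of $B_1,B_2,\dots$ in series.

Let $S$ be finite and nonempty, and choose $i\ge1$ with
$2^{i-1}\le|\partial S|<2^i$. From $B_i$ onward, $G$ is an infinite connected
union of copies of $B_i$ glued at their terminals. If $S$ contained one of
these terminals, it would separate the two terminals of some copy, which is
impossible. So each component of $S$ lies within one copy, or within the part
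of $G$ preceding $B_i$, and has at most $N_i$ vertices. There are fewer than
$2^i$ components. Hence $\log_2|S|\le4\cdot2^i\le8|\partial S|$, and
Lemma~\ref{lem:iso} gives $M_{[1]}>0$.

Let $\pi_i>0$ be the probability that the terminals of $B_i$ are not connected
within it. Then
\[
\pi_i=1-(1-\pi_{i-1}^2)^{2^{2^i}}\ge\tfrac12\min\{1,\,2^{2^i}\pi_{i-1}^2\}.
\]
If $\pi_i<1/2$ for all large $i$, then $2^{-i}\log_2\pi_i$ eventually increases
by at least $1-2^{-i}$ at each step. This is impossible because it is negative.
So $\pi_i\ge1/2$ infinitely often, and by independence almost surely infinitely
many of the $B_i$ are not crossed.
\end{proof}

\section{Related work}\label{sec:related}

On finite graphs, the estimate $c/M_1\le\tau_*\le C(\log n)/M_1$ follows from
the work of Lomonosov and Polesskii~\cite{LP} on network reliability; see also
Karger~\cite{Karger}. On trees, Lyons~\cite{Lyons} characterized percolation by
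a capacity. Mercier, Scarpino and Moore~\cite{MSM} observed in simulations that
sparsification by effective resistance preserves the behavior of epidemics. We
are not aware of an earlier comparison of percolation thresholds under
domination of cuts.

For infinite graphs, Benjamini and Schramm~\cite{BS} asked whether
isoperimetric dimension greater than one implies a nontrivial phase transition.
Duminil-Copin, Goswami, Raoufi, Severo and Yadin~\cite{DGRSY} proved this for
bounded degrees and dimension greater than four. Easo, Severo and
Tassion~\cite{EST} treated all uniformly transient graphs, which corresponds to
$M_2>0$. They also showed, for unweighted graphs, that uniform percolation is
equivalent to an exponential bound on the number of minimal cutsets. The
isoperimetric question for bond percolation was settled in 2026. We refer to
Hartarsky, Severo and Teixeira~\cite{HST}, who treat weighted graphs, and to
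the manuscript \emph{Isoperimetric dimension $>1$ implies $p_c<1$} cited there.
No novelty is claimed here for the isoperimetric case.

Several ingredients of our proofs have known sources. The greedy choice of $Z$
in Lemma~\ref{lem:sum}, and the idea of bounding a sum over cuts by the
probabilities of disjoint percolation events, are adapted from the converse to
Peierls' argument in~\cite{EST}. Thinning is the sprinkling argument
of~\cite{ACCFR}. Theorem~\ref{thm:necessary} uses the second moment method for
random coverings, as in Shepp~\cite{Shepp}. The cutoffs in
Lemma~\ref{lem:forest} are versions of the moats used in network
design~\cite{GW}.

\section{Discussion}

Up to a universal constant, the threshold for uniform percolation depends only
on the weights of the cuts, and it is the reciprocal of a $1$-modulus. Among
moduli of connecting walks, the relevant energy is $\rho/\log(1/\rho)$. Every
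$p>1$ gives a sufficient condition for percolation, and these conditions cover
more graphs as $p$ decreases to $1$.

Some limitations should be noted. The upper bounds use the modulus from every
vertex to the root. This cannot be avoided, since there are transient trees
with critical probability one~\cite{Lyons}. The results concern bond
percolation on undirected graphs, and the examples of Bassil~\cite{Bassil} show
that even the cutset theorems of~\cite{EST} do not carry over directly to site
percolation. We also do not know whether the factor $(\log\log n)^2$ in
Theorem~\ref{thm:main} has the right exponent.

The most interesting remaining question concerns Theorem~\ref{thm:dual}. That
formula is accurate up to constants, but the family $\Rel$ is itself defined
through percolation. In the networks built in Section~\ref{sec:modulus}, each
vertex reaches the root along a single prescribed route. Can $\Rel$ be replaced
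by the family of weighted trees in which $\sum_e e^{-\nu(e)}\le1/4$ along every
path to the root? A positive answer would give an entirely deterministic
formula for the threshold of every graph, up to a universal factor.

\end{document}
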